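\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sect}[2]{\bigskip\noindent{\bf \S #1. #2.}}

\begin{document}
\title[Small cycles near circles and Siegel disks]{Small cycles near circles and Siegel disks:\\ the optimal arithmetical condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit arithmetical condition on an irrational number $\theta$, satisfied by every Brjuno number, with the following properties:
\begin{itemize}
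\item If the condition holds, then an analytic circle diffeomorphism with rotation number $\theta$ is either analytically linearizable or has complex periodic orbits accumulating on the circle.
\item If it fails, then there is such a diffeomorphism for which neither happens.
\end{itemize}
This determines P\'erez-Marco's class $\cH'$. It follows that periodic orbits accumulate on the boundary of any Siegel disk with Brjuno rotation number whose closure lies in a Jordan domain where the map is injective.

As a corollary, we prove Zakeri's conjecture on Siegel quadratic polynomials whose critical point is not on the boundary of the Siegel disk. Repelling cycles accumulate on that boundary and the critical point is not accessible. Hence the Julia set has no biaccessible points.
\end{abstract}
\maketitle

\sect{1}{Introduction} Let $T$ be the translation $z\mapsto z+2\pi$. A {\it circle map} is an increasing real-analytic diffeomorphism $F$ of $\R$ which commutes with $T$. Its {\it rotation number} $\theta=\lim F^n(x)/(2\pi n)$ is assumed irrational throughout. We call $F$ {\it linearizable} if $F(\ell(x))=\ell(x+2\pi\theta)$ for some real-analytic diffeomorphism $\ell$ commuting with $T$.

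We call $|\im z|$ the {\it height} of $z$, and write $B_\Delta$ for the band of points of height less than $\Delta$. Let $\FF(\theta,\Delta)$ be the set of circle maps with rotation number $\theta$ which extend to injective holomorphic maps $B_\Delta\to\C$. Every circle map belongs to such a set. A {\it cycle in $B_\Delta$} is a periodic orbit of the induced map on the cylinder $\C/2\pi\Z$ all of whose points lie in $B_\Delta$. We say that $F$ has {\it small cycles} if it has a cycle in every band $B_\delta$.

A linearizable map has no small cycles. Arnold proposed that the converse should hold, so that a failure of linearization would always be visible through periodic orbits in the complex domain (see \cite{Arnold}, \cite{PM1}). P\'erez-Marco showed that this is false for some rotation numbers. The set of rotation numbers for which it is true is denoted by $\cH'$ \cite{PM2}. Our main result, Theorem~\ref{main}, is an arithmetical description of $\cH'$. It shows in particular that $\cH'$ contains all Brjuno numbers.

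The motivation comes from Siegel disks. Let $f$ be holomorphic, with a linearizable fixed point of multiplier $e^{2\pi i\theta}$. The {\it Siegel disk} $S$ is the largest domain around this point on which $f$ is conformally conjugate to a rotation of a disk. When $f$ is a polynomial with connected Julia set, a point of the Julia set is {\it accessible} if an external ray lands there, and {\it biaccessible} if at least two do. For $f(z)=z^2+c$, Zakeri \cite{Zakeri} proved that every biaccessible point eventually maps to the critical point $0$. He conjectured that if $0\notin\partial S$, then cycles accumulate on $\partial S$ and $0$ is not accessible. We prove this in \S 9, as a special case of a statement about arbitrary holomorphic maps. Siegel disks with a critical point on the boundary are not considered here.

\sect{2}{Arithmetical conditions} Let $\|x\|$ be the distance from $x$ to $\Z$. For irrational $\theta$ put
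$$\theta_0=\|\theta\|,\qquad \theta_{n+1}=\|1/\theta_n\|,\qquad \beta_n=\theta_0\cdots\theta_{n-1},\qquad L_n=\log(1/\theta_n).$$
Thus $\beta_0=1$ and $\beta_{n+1}<\beta_n/2$. Let $p_k/q_k$ be the usual convergents of $\theta$, and let $\eta_0=\{\theta\}$, $\eta_{k+1}=\{1/\eta_k\}$. If $\theta_n=\|\eta_k\|$, then either $\theta_n=\eta_k$ and $\theta_{n+1}=\|\eta_{k+1}\|$, or $\theta_n=\eta_k\eta_{k+1}$ and $\theta_{n+1}=\|\eta_{k+2}\|$. Hence each $\theta_n$ equals $\|\eta_k\|$ for some $k\ge n$, and then $\beta_n$ is comparable to $1/q_k$. The following classes are standard:
\begin{itemize}
\item $\theta\in\cH$ if every circle map with rotation number $\theta$ is linearizable.
\item $\theta\in\cH'$ if every circle map with rotation number $\theta$ is linearizable or has small cycles.
\item $\theta\in\cB$ (the Brjuno condition) if $\sum\beta_nL_n<\infty$, or equivalently $\sum(\log q_{k+1})/q_k<\infty$.
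\item $\theta\in\cB'$ (the P\'erez-Marco condition) if $\sum\beta_n\log^+L_n<\infty$, or equivalently $\sum(\log^+\log q_{k+1})/q_k<\infty$.
\end{itemize}

We need one more. For $0<\theta<1/2$ and $L=\log(1/\theta)$, define
$$h_\theta(x)=\frac1\theta\int_0^x\exp(-Le^{-s})\,ds\qquad(x\ge0).$$
For any irrational $\theta$ and $m\ge0$, put $x_{m,m}=1$ and $x_{m,n+1}=h_{\theta_n}(x_{m,n})$ for $n\geq m$. Since $h_\theta(x)\le x/\theta$, the sequence $\beta_nx_{m,n}$ decreases with $n$.

\medskip\noindent
{\bf Definition.} We write $\theta\in\cA$ if $\lim_{n\to\infty}\beta_nx_{m,n}>0$ for every $m\ge0$.

\begin{lem}\label{h}
Let $0<\theta<1/2$ and $h=h_\theta$.
\begin{enumerate}
\item[(a)] $h'$ is increasing, $h'\ge1$, and $h'(x)\ge3/2$ for $x\ge1$.
\item[(b)] $h(x)\ge x\,\theta^{-1/e}$ for $x\ge1$.
\item[(c)] $x-\log^+L-1\le\theta h(x)\le\max(x-\log L,0)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
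We have $h'(x)=\theta^{e^{-x}-1}$ and $2^{1-1/e}>3/2$, which gives (a). By Jensen's inequality $h(x)/x\ge\theta^{(1-e^{-x})/x-1}$, which gives (b). The lower bound in (c) follows from $1-\exp(-Le^{-s})\le\min(1,Le^{-s})$. For the upper bound, the integrand is at most $1$, and if $L>1$ its integral over $[0,\log L]$ is $\int_1^Le^{-v}\,dv/v<1$.
\end{proof}

\begin{prop}\label{incl}
We have $\cB\subsetneq\cA\subsetneq\cB'$. Moreover, $\theta\in\cA$ whenever $\log^+L_n=O(\beta_n^{-1/3})$.
\end{prop}

\begin{proof}
Fix $m$ and write $x_n=x_{m,n}$. By Lemma~\ref{h}(b) and (c),
$$x_n\ge\Big(\frac{\beta_m}{\beta_n}\Big)^{1/e},\qquad \beta_{n+1}x_{n+1}\ge\beta_nx_n\Big(1-\frac{\log^+L_n+1}{x_n}\Big).$$
If $\log^+L_n=O(\beta_n^{-1/3})$, then $\sum(\log^+L_n+1)/x_n<\infty$ because $1/e>1/3$. Hence $\lim\beta_nx_n>0$ and $\theta\in\cA$. This applies whenever $\beta_nL_n$ is bounded. It therefore covers all Brjuno numbers, and also the non-Brjuno numbers with $\beta_nL_n$ bounded above and below.

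Now take $m=0$. By Lemma~\ref{h}(c),
$$\beta_{n+1}x_{n+1}\le\beta_nx_n-\beta_n\min(x_n,\log L_n)+\beta_n,$$
so $\sum\beta_n\min(x_n,\log L_n)$ converges. If $\theta\in\cA$, then $\beta_nx_n$ stays away from $0$, so the minimum equals $\log L_n$ for large $n$. Thus $\theta\in\cB'$.

Finally, let $\theta$ have partial quotients $a_1=2$, $a_{n+1}=\lceil\exp\exp(a_n+1)\rceil$. Then $1/\theta_{n-1}\le\log L_n\le2/\theta_{n-1}$ for $n\ge1$, so $\theta\in\cB'$. On the other hand $x_1\le1/\theta_0$, and Lemma~\ref{h}(c) gives $x_n\le1/\theta_{n-1}$ by induction. Hence $\beta_nx_n\le\beta_{n-1}\to0$ and $\theta\notin\cA$.
\end{proof}

\sect{3}{Earlier results} Of the four standard classes, three are well understood.

\begin{thm}\label{old}
\begin{enumerate}
\item[(a)] The class $\cH$ has an explicit arithmetical description. It contains the Diophantine numbers and is strictly smaller than $\cB$ \cite{Y3}.
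\item[(b)] Every holomorphic germ with multiplier $e^{2\pi i\theta}$ is linearizable if and only if $\theta\in\cB$ \cite{Y2}.
\item[(c)] Every nonlinearizable germ with multiplier $e^{2\pi i\theta}$ has cycles accumulating on the fixed point if and only if $\theta\in\cB'$ \cite{PM1}.
\end{enumerate}
\end{thm}

Through the correspondence between germs and circle maps in \cite{PM2}, part (c) gives $\cH\subset\cH'\subset\cB'$. To our knowledge no description of $\cH'$ was available, and it was not known whether $\cB\subset\cH'$.

For quadratic polynomials we have the following.

\begin{thm}\label{quad}
Let $f(z)=z^2+c$ have a fixed Siegel disk $S$ with rotation number $\theta$.
\begin{enumerate}
\item[(a)] $\theta\in\cB$ \cite{Y2}.
\item[(b)] If $0\notin\partial S$, then $\C\setminus\overline S$ is connected and $f$ is injective on $\overline S$ \cite[Lemma 1]{Zakeri}. Such polynomials exist \cite{Herman}.
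\item[(c)] The orbit of every biaccessible point contains $0$ \cite[Theorem 3]{Zakeri}.
\item[(d)] If all partial quotients of $\theta$ exceed a certain universal constant, then every neighborhood of $\overline S$ contains infinitely many cycles \cite[Theorem C]{AC}.
\end{enumerate}
\end{thm}

Zakeri proved his conjecture under the additional hypothesis $\theta\in\cH'$ \cite[Proposition 3]{Zakeri}. Part (d), due to Avila and Cheraghi, settles it for rotation numbers of high type by means of near-parabolic renormalization. From these two theorems we use only Theorem~\ref{quad}(a)--(c), and only in \S 9.

Our method owes much to the same sources. The renormalization of circle maps, and its reversal to build counterexamples, are due to Yoccoz \cite{Y3}. P\'erez-Marco \cite{PM1} observed that when there is no fixed point, Harnack's inequality applies to $\log|F(z)-z|$. As a result, renormalization costs only $\log L$ of the width of the band, instead of $L$. The new point here concerns bands which are {\it narrower} than $\log L$. We show that renormalization still produces a band of width about $h_\theta(\Delta)$, which is then roughly a positive power of $1/\theta$, and we show by an explicit model that this is sharp.

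\sect{4}{Circle maps} From now on $C$ denotes an absolute constant which may change from line to line. A circle map $F$ generates with $T$ a group $\Gamma_F\cong\Z^2$. Two circle maps are {\it equivalent} if their groups are conjugate by a real-analytic diffeomorphism of $\R$. In particular, we may compose $F$ with a power of $T$ or conjugate it by $z\mapsto-z$. By these two operations the rotation number $\theta$ can be changed into $\|\theta\|$, without affecting bands or cycles. We call this {\it normalizing} $F$.

\begin{lem}\label{equiv}
\begin{enumerate}
\item[(a)] Let $F$ and $\widetilde F$ be equivalent. If $F$ is linearizable, so is $\widetilde F$. If $F$ has small cycles, so does $\widetilde F$.
\item[(b)] A circle map with rotation number $\theta_m$ is equivalent to one with rotation number $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $F$ is linearizable exactly when $\Gamma_F$ is analytically conjugate to a group of translations. This gives the first assertion.

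Suppose $F$ has a cycle in $B_\delta$. Following it, and applying $T^{\pm1}$ when necessary, we obtain a closed chain of points within distance $\delta$ of a fixed compact interval. Each step of the chain is $F$ or $T^{\pm1}$, and the product of the steps is a nontrivial element of $\Gamma_F$. Transport the chain by the conjugacy and write each step as a fixed word in $\widetilde F^{\pm1},T^{\pm1}$. As $\delta\to0$, we get closed chains in arbitrarily thin bands whose steps have product $\widetilde F^aT^b$ with $(a,b)\ne(0,0)$. Since $\widetilde F$ is injective on a thin band and commutes with $T$, the first point $z$ of such a chain satisfies $\widetilde F^a(z)+2\pi b=z$, with all intermediate iterates in the band. This forces $a\ne0$, so $z$ lies on a cycle.

(b) Since $\theta$ and $\theta_m$ are in the same $GL(2,\Z)$-orbit, the group has a basis $(A,A')$ whose rotation numbers are $t>0$ and $\theta t$. The quotient $\R/\langle A\rangle$ is a real-analytic circle, hence analytically diffeomorphic to $\R/2\pi\Z$. In the resulting coordinate $A=T$, and $A'$ has rotation number $\theta$.
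\end{proof}

\begin{lem}\label{stable}
Let $F\in\FF(\theta,\Delta)$. If all forward orbits starting in some band $B_\delta$ stay in $B_\Delta$, then $F$ is linearizable.
\end{lem}

\begin{proof}
The averages $\frac1N\sum_{j<N}(F^j-2\pi j\theta)$ have bounded imaginary part on $B_\delta$ and are within $2\pi$ of the identity on $\R$. So a subsequence converges to a holomorphic map $g$ which commutes with $T$ and satisfies $g\circ F=g+2\pi\theta$ on $\R$. The real zeros of $g'$ form an $F$-invariant set which is finite modulo $2\pi$, hence empty. Thus $\ell=g^{-1}$ linearizes $F$.
\end{proof}

\begin{lem}\label{koebe}
The set $\FF(\theta,\Delta)$ is compact for locally uniform convergence. If $F\in\FF(\theta,\Delta)$ and $z$ has height $y\le\Delta-2$, then
$$|F(z)-z-2\pi\theta|+|F'(z)-1|\le Ce^{y-\Delta}.$$
\end{lem}

\begin{proof}
The maps are univalent, with $F(0)$ bounded and $F(2\pi)-F(0)=2\pi$. Together with continuity of the rotation number, this gives compactness. The function $F''/F'$ is periodic with mean zero, and $|F''/F'|\le4$ on $B_{\Delta-1}$ by Koebe's theorem. Its Fourier series then gives $|F''/F'|\le Ce^{y-\Delta}$. Both $\log F'$ and $F(z)-z-2\pi\theta$ are periodic and have real zeros, so the estimate follows by integrating twice.
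\end{proof}

\sect{5}{Changes of coordinate} We collect three standard constructions, with the estimates we need.

\begin{lem}\label{qc}
Let $\mu$ be a Beltrami coefficient on $\C$ which is invariant under $T$ and under complex conjugation. Suppose $|\mu|\le\eps(y)\le1/3$ at height $y$. Let $\chi$ be the quasiconformal homeomorphism of $\C$ with coefficient $\mu$ which fixes $0$ and $2\pi$. Then $\chi$ commutes with $T$ and with conjugation, and at height $y$,
$$|\im\chi(z)-\im z|\le C+C\int_0^y\eps(t)\,dt.$$
\end{lem}

\begin{proof}
The symmetries follow from uniqueness. Let $\im z=y>0$. Since $\chi$ is $2$-quasiconformal and $\chi(z+2\pi)-\chi(z)=2\pi$, quasisymmetry gives $|\chi(z+s)-\chi(z)|\le C$ for $0\le s\le2\pi$. Let $m/2\pi$ be the modulus of the image under $\chi$ of the annulus $\{0<\im<y\}/T$. Then $|m-\im\chi(z)|\le C$. Put $k=(1+\eps)/(1-\eps)$. The length-area inequality for horizontal circles gives $m\ge\int_0^ydt/k(t)$, and for vertical segments it gives $m\le\int_0^yk(t)\,dt$. Finally $1\le k\le1+3\eps$.
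\end{proof}

\begin{lem}\label{flow}
Let $V$ be holomorphic, $2\pi$-periodic and zero-free near $\overline{B_D}$, and positive on $\R$. Suppose $|V|\le M(y)$ at height $y$, where $M$ is continuous. Put
$$\Phi(z)=\int_0^z\frac{d\zeta}{V(\zeta)},\qquad P=\Phi(2\pi),\qquad\tau(y)=\int_0^y\frac{dt}{M(t)}.$$
Then the inverse of $\Phi|_\R$ extends to an injective holomorphic map $\Psi$ on $B_{\tau(D)}$, with $\Psi'=V\circ\Psi$ and $\Psi(w+P)=\Psi(w)+2\pi$. Points of height at most $\tau(y)$ are sent by $\Psi$ to points of height at most $y$.
\end{lem}

\begin{proof}
For real $s$, let $\Psi(s+it)$ be the solution of $dz/dt=iV(z)$ starting at $\Phi^{-1}(s)\in\R$. Along it, $\tau(|\im z|)$ changes at speed at most $1$. So the solution exists for $|t|<\tau(D)$ and obeys the stated bound. We have $\Phi\circ\Psi={\rm id}$, and the other properties follow from this and the periodicity of $V$.
\end{proof}

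\begin{lem}\label{fatou}
There is an absolute constant $0<\eps_0<1/100$ with the following property. Let $Q=\{|\re w|<X\}\cap B_Y$, where $20\le X\le\infty$ and $Y\ge20$. Let $G$ be holomorphic on $Q$ and real on the real axis, with
$$|G(w)-w-2\pi|+|G'(w)-1|\le\eps(t)\le\eps_0\quad\text{at height }t.$$
Put $E=C(1+\int_0^Y\eps)$, with $C$ large enough. Then there is a set $\Sigma\subset Q$, on which $0\le\re w\le2\pi+\eps_0$, such that:
\begin{enumerate}
\item[(a)] A $G$-orbit in $Q$ meets $\Sigma$ at most once. If $\re w<0\le\re G(w)$ and $G(w)\in B_{Y-2}$, then $G(w)\in\Sigma$.
\item[(b)] The union of the orbits in $Q$ which meet $\Sigma$ is open. It carries an injective holomorphic function $\phi$, real on the real axis, with $\phi\circ G=\phi+2\pi$.
\item[(c)] $|\im\phi(w)-\im w|\le E$ on $\Sigma$, and $\phi(\Sigma)+2\pi\Z\supset B_{Y-E}$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $G$ is injective, since $Q$ is convex and $\re G'>0$. Put
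$$H(s+it)=it+\frac{s}{2\pi}\,(G(it)-it),\qquad0\le s\le2\pi,\quad|t|<Y-1.$$
At height $|t|$, the map $H$ is within $C\eps(|t|)$ of the identity in the $C^1$ sense. So it is a diffeomorphism onto a curvilinear rectangle, whose left side lies on the imaginary axis and whose right side is the $G$-image of the left side. Let $\Sigma$ be this rectangle without its right side. Part (a) holds because $G$ increases real parts and maps the two halves of $Q$ to the two sides of the curve $G(Q\cap i\R)$.

Extend the Beltrami coefficient of $H$ periodically, and by zero for $|t|\ge Y-1$. Let $\chi$ be given by Lemma~\ref{qc}. Define $\phi=\chi\circ H^{-1}$ on $\Sigma$, and extend it by $\phi\circ G=\phi+2\pi$. This function is continuous and injective. It is holomorphic off the iterates of the imaginary axis, hence everywhere. Part (c) is the estimate of Lemma~\ref{qc}.
\end{proof}

\sect{6}{Renormalization} Let $F\in\FF(\theta,\Delta)$. We call $z'$ a {\it successor} of $z$ if $z'\equiv F^k(z)$ modulo $2\pi$ for some $k\ge1$, and $z,F(z),\dots,F^k(z)$ all lie in $B_\Delta$.

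\begin{prop}\label{ren}
There is an absolute constant $C_1\ge1$ with the following property. Let $0<\theta<1/2$ and $\Delta>C_1$, and suppose $F\in\FF(\theta,\Delta)$ has no fixed point in $B_\Delta$. Put
$$\theta'=\|1/\theta\|,\qquad\Delta'=h_\theta(\Delta-C_1).$$
Then there are a map $R\in\FF(\theta',\Delta')$ equivalent to $F$ and a $2\pi$-periodic function $\iota:B_{\Delta'}\to B_\Delta$ such that:
\begin{enumerate}
\item[(a)] If $\zeta$ and $R(\zeta)$ lie in $B_{\Delta'}$, then $\iota(R(\zeta))$ is a successor of $\iota(\zeta)$.
\item[(b)] If $z$ has height $y$ and $y+C_1<\theta\Delta'$, then $z$ has a successor $\iota(\zeta)$, where $\zeta$ has height at most $(y+C_1)/\theta$.
\end{enumerate}
In particular, if $F$ has no cycle in $B_\Delta$, then $R$ has none in $B_{\Delta'}$.
\end{prop}

\begin{proof}
Write $h=h_\theta$ and $L=\log(1/\theta)$. The constant $C_1$ is fixed in Step 3, and the earlier constants do not depend on it.

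{\it Step 1.} Let $V(z)=(F(z)-z)/2\pi$. By Lemma~\ref{koebe}, $|V|\le1$ on $B_{\Delta_1}$, where $\Delta_1=\Delta-C$. We may assume $\Delta_1\ge3$. The function $V$ has no zeros, is positive on $\R$, and equals $\theta$ at some real point $x_0$. Hence $V=\theta e^u$, where $u$ is periodic and real on $\R$, $u(x_0)=0$, and $\re u\le L$ on $B_{\Delta_1}$.

Write $L-u(z)=\sum c_ke^{ikz}$. On the line $\im z=y$, the nonnegative function $\re(L-u)$ has Fourier coefficients $c_k\cosh(ky)$. Therefore $|c_k|\le2c_0e^{-|k|\Delta_1}$. Evaluating at $x_0$ gives $L\ge c_0/2$, so $|c_k|\le4Le^{-|k|\Delta_1}$. Summing the series and using $u(x_0)=0$, we find an absolute constant $C_0$ such that, with $D=\Delta-C_0<\Delta_1$,
\begin{equation}\label{harnack}
|u|,\ |u'|\ \le\ \lambda(y):=Le^{y-D}\qquad\text{at height }y\le D.
\end{equation}

{\it Step 2.} Apply Lemma~\ref{flow} with $M(y)=\theta e^{\lambda(y)}$. The derivative $\tau'=e^{L-\lambda}$ is decreasing and at least $1$. By convexity of $h$,
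\begin{equation}\label{tau}
\tau(y)=h(D)-h(D-y)\ge h(y).
\end{equation}
Let $s_0\ge10$ be an absolute constant to be chosen, and put
$$y_0=D-s_0,\qquad Y=\tau(y_0),\qquad\lambda_0=\lambda(y_0)=Le^{-s_0},\qquad\rho=\tau'(y_0)=e^{L-\lambda_0}.$$
Since $\lambda_0\le L/4$ and $Le^{-L/2}\le1$, we have
\begin{equation}\label{room}
\lambda_0e^{\lambda_0}\le e^{-s_0}\rho,\qquad1\le\rho\le1/\theta.
\end{equation}

Define $G=\Phi\circ F\circ\Psi$ on $B_Y$. Let $w$ have height $t=\tau(y)<Y$, and let $z=\Psi(w)$. The segment $[z,F(z)]$ has length at most $2\pi\theta e^{\lambda(y)}\le2\pi$. By \eqref{harnack}, $u$ varies along it by at most $C\theta\lambda(y)e^{\lambda(y)}$. Now
$$G(w)-w=\int_z^{F(z)}\frac{d\zeta}{V(\zeta)},\qquad G'(w)=\big(1+2\pi V(z)u'(z)\big)\frac{V(z)}{V(F(z))}.$$
It follows that
$$|G(w)-w-2\pi|+|G'(w)-1|\le\eps(t):=C\theta\lambda(y)e^{\lambda(y)}.$$
By \eqref{room}, we can choose $s_0$ so that $\eps\le\eps_0$. We also have
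\begin{equation}\label{drift}
\eps\le C\theta\rho,\qquad\int_0^Y\eps(t)\,dt=C\int_0^{y_0}\lambda(y)\,dy\le C\rho.
\end{equation}
Since $G(B_Y)\subset B_{\tau(D)}$, the identity $\Psi\circ G=F\circ\Psi$ extends from $\R$ to $B_Y$. The map $G$ commutes with $K(w)=w-P$. Its mean displacement on $\R$ is $\theta P$, so $|\theta P-2\pi|\le\eps_0$. In particular $P>12$.

{\it Step 3.} Apply Lemma~\ref{fatou} to $G$ with $X=\infty$. A point with $-P\le\re w<0$ needs at most $2/\theta$ iterates of $G$ to reach the closed right half-plane. By \eqref{drift}, these iterates change its height by at most $C\rho$. So there is an absolute constant $C_2$ such that $E\le C_2\rho$ and the following holds:
\begin{itemize}
\item[$(*)$] If $-P\le\re w<0$ and $w$ has height less than $Y-C_2\rho$, then $G^k(w)\in\Sigma$ for some $k\ge1$, and $|\im\phi(w)-\im w|\le C_2\rho$.
\end{itemize}
Put $C_1=C_0+s_0+2C_2+20$. Then $Y\ge20$, as Lemma~\ref{fatou} requires. Since $\tau'\ge\rho$ on $[0,y_0]$, inequality \eqref{tau} gives
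$$Y-2C_2\rho\ge\tau(y_0-2C_2)\ge h(\Delta-C_1)=\Delta'.$$

Every $\zeta\in B_{\Delta'}$ can be written uniquely as $\phi(w)+2\pi j$ with $w\in\Sigma$ and $j\in\Z$, and $(*)$ applies to $K(w)$. Define
\begin{equation}\label{return}
R(\zeta)=\phi(K(w))+2\pi j,\qquad\iota(\zeta)=\Psi(w).
\end{equation}
Since $K$ commutes with $G$, the values of $R$ match along the two sides of $\Sigma$. So $R$ is holomorphic and commutes with $T$. It is injective because $K$ takes distinct $G$-orbits to distinct $G$-orbits. On $\R$, the function $\phi$ extends to an analytic diffeomorphism conjugating $(G,K)$ to $(T,R)$, while $\Psi$ conjugates $(G,K)$ to $(F,T^{-1})$. Hence $R$ is equivalent to $F$ and has rotation number $-1/\theta$. Part (a) follows from $(*)$ and $\Psi\circ G=F\circ\Psi$.

{\it Step 4.} Suppose $z$ has height $y$ and $y+C_1<\theta\Delta'$. Lemma~\ref{h}(c) gives $y<\Delta-C_1-\log L$, so $y<D$ and $\lambda(y)\le1$. By \eqref{harnack}, on the closed band of height $y$ we have
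$$|\im\Phi|\le\frac1\theta\int_0^ye^{\lambda(t)}\,dt\le\frac{y+2}{\theta}<\Delta'.$$
So $\Psi\circ\Phi$ is defined on this band, and it is the identity by analytic continuation. Translate $z$ by a multiple of $2\pi$ so that $w=\Phi(z)$ satisfies $-P\le\re w<0$. By $(*)$, the point $\iota(\zeta)$ with $\zeta=\phi(w)$ is a successor of $z$. The height of $\zeta$ is at most $(y+2)/\theta+C_2\rho\le(y+C_1)/\theta$. This proves (b).

Finally we normalize $R$, replacing $\iota(\zeta)$ by $\iota(-\zeta)$ if a reflection is needed.
\end{proof}

To start the iteration we need a band wider than $C_1$. This is provided by the following version of a lemma of Yoccoz \cite{Y3}. We include a proof in order to keep track of the cycles. The use of the Schwarzian derivative comes from \cite{Y1}.

\begin{prop}\label{start}
Suppose $F\in\FF(\theta,\delta)$ has no cycle in $B_\delta$, and let $\Delta>0$. For all large $m$, the map $F$ is equivalent to a map in $\FF(\theta_m,\Delta)$ with no cycle in $B_\Delta$.
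\end{prop}

\begin{proof}
We may assume $0<\theta<1$. Let $G_k=F^{q_k}-2\pi p_k$ and $d_k(x)=|G_k(x)-x|$. Let $M$ and $d$ be the maximum and minimum of $d_k$ on $\R$. In this proof $A$ and $A_1$ denote constants depending only on $F$ and $\delta$. We use three facts from Denjoy's theory \cite[Chapter I]{MS}. First, $M\to0$ as $k\to\infty$. Second, $\sum_{j<q_{k+1}}d_k(F^j(x))\le2\pi$. Third, $A^{-1}\le G_{k+1}'\le A$, and
$$(F^j)'(x)\le A\,d_k(F^j(x))/d_k(x)\qquad(0\le j\le q_{k+1}).$$
Together they give $\sum_{j<q_{k+1}}(F^j)'(x)^2\le AM/d^2$.

Let $N_j=(F^j)''/(F^j)'$. The chain rule for the Schwarzian derivative reads
\begin{equation}\label{schw}
N_j'-\tfrac12N_j^2=\sum_{i<j}\big((\mathcal SF)\circ F^i\big)\cdot\big((F^i)'\big)^2.
\end{equation}
Evaluating at a real point where $|N_j|$ is largest, we get $|N_j|\le A_1\sqrt M/d$ on $\R$ for $j\le q_{k+1}$.

Fix a large $r$, choose $x$ with $d_k(x)=d$, and let $U$ be the disk of radius $rd$ about $x$. We claim that if $k$ is large, then for all $j\le q_{k+1}$,
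$$F^j(U)\subset B_{\delta/2}\qquad\text{and}\qquad|N_j|\le2A_1\sqrt M/d\ \text{ on }U.$$
Assume this for all $i<j$. Then $|(F^i)'|\le2(F^i)'(x)$ on $U$, so the right side of \eqref{schw} is at most $AM/d^2$ on $U$. As long as $|N_j|\le2A_1\sqrt M/d$ along a radius of $U$, we have $|N_j'|\le AM/d^2$. So $N_j$ changes by at most $ArM/d$, which is less than $A_1\sqrt M/d$ for large $k$. The bound on $N_j$ therefore holds on all of $U$. It implies $|(F^j)'|\le2(F^j)'(x)\le AM/d$, so $F^j(U)$ has diameter at most $ArM<\delta/2$. This proves the claim.

Let $G$ and $K$ be the maps $G_k$ and $G_{k+1}$ in the coordinate $w=2\pi(z-x)/(G_k(x)-x)$. On $|w|<2\pi r$, both $G''/G'$ and $K''/K'$ tend to $0$ as $k\to\infty$. We have $G(0)=2\pi$, and $G'(0)=1$ because $x$ minimizes $d_k$. Thus $G\to T$. Also $G^{-1}(0)<K(0)<0$, and $K'(0)$ is bounded above and below. Every limit of $K$ is therefore an affine map commuting with $T$, namely a translation by a number in $[-2\pi,0]$.

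Apply Lemma~\ref{fatou} with $X=20$, with $Y=\Delta+C$ for a large $C$, and with constant $\eps\le1/Y$. This is possible if first $r$ and then $k$ are large. If $w\in\Sigma$ and $\phi(w)\in B_\Delta$, then $G^j(K(w))\in\Sigma$ for some $j\in\{-1,0,1,2\}$. As in Step 3 above, the first formula in \eqref{return} defines an injective holomorphic map $R$ on $B_\Delta$. Since $G_k$ and $G_{k+1}$ generate $\Gamma_F$, the map $R$ is equivalent to $F$. Its rotation number is $-\eta_{k+1}$.

One step of $R$ corresponds to $q_{k+1}+jq_k>0$ steps of $F$ inside $B_\delta$; for $j=-1$ this uses the injectivity of $F$. Hence $R$ has no cycle in $B_\Delta$. For large $m$ we have $\theta_m=\|\eta_{k+1}\|$ with $k$ large, and it remains to normalize $R$.
\end{proof}

\sect{7}{Antirenormalization} We now show that Proposition~\ref{ren} is sharp, apart from the value of the constant. By a {\it linearizing map} for $F\in\FF(\theta,\Delta)$ we mean a holomorphic map $\ell:B_r\to B_\Delta$ which is real on $\R$, commutes with $T$, and satisfies $\ell(z+2\pi\theta)=F(\ell(z))$. The mean of $\im\ell$ on the line $\im z=y$ equals $y$, so necessarily
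\begin{equation}\label{width}
r\le\Delta.
\end{equation}

\begin{prop}\label{anti}
There is an absolute constant $C_3$ with the following property. Let $0<\theta<1/2$, $\theta'=\|1/\theta\|$ and $\Delta\ge1$. Then there are a number $\Delta'$ with
$$\Delta\le\Delta'\le h_\theta(\Delta+C_3)$$
and a continuous map $\Xi:\FF(\theta',\Delta')\to\FF(\theta,\Delta)$ such that, for $F=\Xi(R)$:
\begin{enumerate}
\item[(a)] If $F$ has a cycle of period $k$ in $B_\Delta$, then $R$ has a cycle of period less than $k$ in $B_{\Delta'}$.
\item[(b)] If $F$ has a linearizing map $B_r\to B_\Delta$, then $R$ has a linearizing map $B_{r/\theta}\to B_{\Delta'}$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: the model.} Let $b\ge9$ be a parameter, to be fixed in Step 3. Put $L=\log(1/\theta)$, $\nu=2Le^{-b-10}$, and
$$V(z)=\kappa\exp(\nu\cos z),\qquad\kappa=\frac{\theta}{2\pi}\int_0^{2\pi}e^{-\nu\cos x}\,dx.$$
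Then $\theta\le\kappa\le\theta e^\nu$ and $|V(x+iy)|\le V(iy)$. For $y\ge0$,
$$\theta\exp(Le^{y-b-10})\le V(iy)\le\theta\exp(4Le^{y-b-10}).$$
In particular $|V|\le2/3$ on $B_{b+7}$. Apply Lemma~\ref{flow} with $D=b+7$ and $M(y)=V(iy)$, and put $Y=\tau(b)$. We have
$$P=2\pi/\theta>4\pi,\qquad\Psi(\pm i\tau(y))=\pm iy,\qquad|\Psi'|\le2/3,\qquad\tau'\ge3/2,$$
and $3b/2\le Y\le h_\theta(b+10)$.

Let $F_V$ be the time-$2\pi$ map of the flow $\dot z=V(z)$. It is injective on $B_b$, and $\Phi\circ F_V=\Phi+2\pi$. The domain $\Omega=\Psi(B_Y)\subset B_b$ is invariant under the flow in both directions, and it contains the segment $(-ib,ib)$.

{\it Step 2: inserting $R$.} Put $\Delta'=Y+c$, where $c$ is a large absolute constant. Let $R\in\FF(\theta',\Delta')$. Undo the normalization to obtain $R_*\in\FF(1/\theta,\Delta')$, and put $\gamma(w)=R_*(w-P)$. By Lemma~\ref{koebe},
\begin{equation}\label{gamma}
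|\gamma(w)-w|+|\gamma'(w)-1|\le Ce^{-c}e^{t-Y}\qquad\text{at height }t\le Y.
\end{equation}
Fix a smooth function $\omega:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define
$$\sigma(w)=w+\omega(\re w)\,\omega(Y-|\im w|)\,(\gamma(w)-w).$$
For large $c$, this is a diffeomorphism of $\C$ within $1/100$ of the identity in the $C^1$ norm. It is the identity for $\re w\le0$ and outside $B_Y$. For $\re w\ge1$ it commutes with $T$, and it equals $\gamma$ at heights less than $Y-1$. Hence $\sigma^{-1}T\sigma=T\circ\Theta$, where $\Theta$ is a diffeomorphism supported in the rectangle
$$Z=[-2\pi,1]+i[-Y,Y].$$
The translates of $Z$ by $P\Z$ are disjoint. Let $\widehat T$ be the diffeomorphism of $\C$ which commutes with $w\mapsto w+P$, equals $T\circ\Theta$ on $Z$, and equals $T$ off $Z+P\Z$. It increases real parts by amounts between $6$ and $7$.

The map $\widehat T$ sends the half-plane $\re w<-2\pi$ onto the half-plane $\re w<0$. So the strip $\Pi=\{-2\pi\le\re w<0\}$ is a fundamental domain for $\widehat T$. Extend the identity on $\Pi$ to a homeomorphism $\widehat\sigma$ of $\C$ with $\widehat\sigma\circ\widehat T=T\circ\widehat\sigma$. We have $\sigma\circ\widehat T=T\circ\sigma$ for $1-P<\re w<P-2\pi$, so $\widehat\sigma=\sigma$ for $1-P<\re w<P$. In particular, for $w\in\Pi\cap B_{Y-1}$ we get $\widehat\sigma(w+P)=\gamma(w+P)=R_*(\widehat\sigma(w))$. By equivariance,
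\begin{equation}\label{conj}
\widehat\sigma(w+P)=R_*(\widehat\sigma(w))\qquad\text{whenever }\widehat\sigma(w)\in B_{Y-1}.
\end{equation}

{\it Step 3: straightening.} Define $\widehat F=\Psi\circ\widehat T\circ\Psi^{-1}$ on $\Omega$, and $\widehat F=F_V$ on $B_b\setminus\Omega$. This is $F_V$ composed with a diffeomorphism supported in $\Psi(Z)+2\pi\Z$. So it is smooth and injective. A point of $B_b$ lies in $\Omega$ if and only if its image does.

Let $\mu$ be the Beltrami coefficient of $\sigma\circ\Psi^{-1}$ on $\Psi([0,1]+i[-Y,Y])$, extended periodically and by zero elsewhere. For $s+it\in Z$ with $|t|=\tau(y)$, the height of $\Psi(s+it)$ is within $5$ of $y$, and
\begin{equation}\label{depth}
Y-|t|\ge b-y.
\end{equation}
By \eqref{gamma}, it follows that $|\mu|\le Ce^{-c}e^{y-b}$ at height $y\le b$. Also $\mu=0$ at greater heights. So the map $\chi$ of Lemma~\ref{qc} changes heights by at most an absolute constant $C_4$. Now fix $b=\Delta+C_4+8$. The required bounds on $\Delta'$ hold with $C_3=C_4+18+c$.

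We check that $\widehat F$ preserves $\mu$ on $B_{b-8}$. If $z\notin\Psi(Z)+2\pi\Z$, then $\widehat F=F_V$ near $z$, and $\mu$ vanishes at $z$ and at $F_V(z)$. If $z=\Psi(w)$ with $w\in Z$, then $w$ and $\widehat T(w)$ lie in $B_{Y-2}$ by \eqref{depth}. Near both $z$ and $\widehat F(z)$, the coefficient $\mu$ is then that of $\sigma\circ\Psi^{-1}$, and in this chart $\widehat F$ is the translation $T$.

Therefore $F=\Xi(R)=\chi\circ\widehat F\circ\chi^{-1}$ is holomorphic and injective on $B_\Delta$. It is real on $\R$ and commutes with $T$. It depends continuously on $R$, since $\widehat F$ and $\mu$ do. On $\chi(\Omega)$ define $\Lambda=\widehat\sigma\circ\Psi^{-1}\circ\chi^{-1}$. By \eqref{conj},
\begin{equation}\label{Lambda}
\Lambda\circ F=T\circ\Lambda,\qquad\Lambda\circ T=R_*\circ\Lambda\ \text{ where }\Lambda\in B_{Y-1}.
\end{equation}
On $\R$ these relations show that $F$ has rotation number $\theta$. By the choice of $\mu$, the map $\Lambda$ is holomorphic near $\chi(\Psi(\Pi\cap B_{Y-1}))$.

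{\it Step 4.} We claim that a two-sided $F$-orbit in $B_\Delta$ whose real parts tend to $\pm\infty$ as time tends to $\pm\infty$ lies in $\chi(\Omega)$, and is mapped by $\Lambda$ into $B_{Y-1}$.

Indeed, its preimage under $\chi$ is an $\widehat F$-orbit in $B_{b-8}$ which crosses the imaginary axis. If it were outside $\Omega$, the crossing step would follow a flow line of $V$ through a point of $(-ib,ib)\subset\Omega$. This is impossible, since $\Omega$ is invariant under the flow. So the orbit lies in $\Omega$ and has a point $\Psi(w)$ with $w\in\Pi\cap B_Y$. By \eqref{depth}, $w\in B_{Y-1}$. The $\Lambda$-image of the orbit is $w+2\pi\Z$, which proves the claim.

To prove (a), suppose $F^k(z)=z+2\pi l$, with the orbit of $z$ in $B_\Delta$. If this orbit were outside $\chi(\Omega)$, it would give a cycle of $F_V$. Applying $\Phi$ we would get $2\pi k=lP$, contradicting the irrationality of $\theta$. So it corresponds to an orbit with $\widehat T^k(w)=w+lP$. Since $P>12$, we have $0<l<k$. The claim applies to the orbit of each point $z+2\pi n$. By \eqref{Lambda}, the points $\zeta_n=\Lambda(z+2\pi n)$ form an $R_*$-orbit in $B_{Y-1}$, with $\zeta_l=\zeta_0+2\pi k$. This is a cycle of period at most $l$.

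To prove (b), let $\ell:B_r\to B_\Delta$ be a linearizing map for $F$. The claim applies to the orbit of each point $\ell(z)$. So $\ell_*(\zeta)=\Lambda(\ell(\theta\zeta))$ is defined on $B_{r/\theta}$ and has values in $B_{Y-1}$. By \eqref{Lambda},
$$\ell_*(\zeta+2\pi)=\ell_*(\zeta)+2\pi,\qquad\ell_*(\zeta+P)=R_*(\ell_*(\zeta)).$$
Every $\zeta$ has a translate by $2\pi\Z$ for which $\ell(\theta\zeta)\in\chi(\Psi(\Pi\cap B_{Y-1}))$, so $\ell_*$ is holomorphic. Thus $\ell_*$ is a linearizing map for $R_*$, and normalizing gives one for $R$.
\end{proof}

\sect{8}{The main theorem} We can now combine the two constructions.

\begin{thm}\label{main}
We have $\cH'=\cA$. That is:
\begin{itemize}
\item If $\theta\in\cA$, then every circle map with rotation number $\theta$ is linearizable or has small cycles.
\item If $\theta\notin\cA$, then there is a nonlinearizable circle map with rotation number $\theta$ which has no cycle in some band.
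\end{itemize}
\end{thm}

Yoccoz's description of $\cH$ has a similar form. There the role of $h_\theta(x)$ is played by the function equal to $e^x$ for $x\le L$ and to $(x-L+1)/\theta$ for $x\ge L$. A band of bounded width thus gains only a bounded amount from a very large partial quotient. By Lemma~\ref{h}(b), it gains a power of that quotient when there are no cycles. This is why $\cH'$ contains $\cB$ while $\cH$ does not.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta\in\cA$, and let $F$ have rotation number $\theta$ and no small cycles. Put $\Delta_m=1+3C_1$. By Proposition~\ref{start}, for some $m$ there is a map $F_m\in\FF(\theta_m,\Delta_m)$, equivalent to $F$, with no cycle in $B_{\Delta_m}$. Define $\Delta_{n+1}=h_{\theta_n}(\Delta_n-C_1)$. By Lemma~\ref{h}(a) and induction,
$$\Delta_n\ge x_{m,n}+3C_1\qquad(n\ge m).$$
So Proposition~\ref{ren} can be applied indefinitely. It gives maps $F_n\in\FF(\theta_n,\Delta_n)$, equivalent to $F$ and without cycles in $B_{\Delta_n}$, together with functions $\iota_n:B_{\Delta_{n+1}}\to B_{\Delta_n}$. Since $\theta\in\cA$, there is $a>0$ with $\beta_n\Delta_n\ge a$ for all $n\ge m$.

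Choose $k\ge m$ with $(1+2C_1)\beta_k<a$, and let $z_k\in B_1$. We construct points $z_n$ for $n\ge k$, whose heights $y_n$ satisfy
$$\beta_ny_n\le\beta_k+C_1\sum_{k\le j<n}\beta_j.$$
Given $z_n$, this bound implies $\beta_n(y_n+C_1)<a\le\beta_{n+1}\Delta_{n+1}$. By Proposition~\ref{ren}(b), $z_n$ has a successor $\iota_n(z_{n+1})$ with $\beta_{n+1}y_{n+1}\le\beta_n(y_n+C_1)$. This continues the construction.

Let $e_n\in\{0,1,\dots,\infty\}$ be the number of steps for which the $F_n$-orbit of $z_n$ remains in $B_{\Delta_n}$. By Proposition~\ref{ren}(a), $e_n\ge e_{n+1}+1$ for all $n$. Hence $e_k=\infty$. Since $z_k\in B_1$ was arbitrary, $F_k$ is linearizable by Lemma~\ref{stable}. So is $F$, by Lemma~\ref{equiv}(a).

Now let $\theta\notin\cA$. Choose $m_0$ such that $x_n=x_{m_0,n}$ satisfies $\beta_nx_n\to0$. By Lemma~\ref{h}(b) we have $x_n\to\infty$, so there is $m$ with $x_m\ge1+3C_3$. Start with $\Delta_m=1$, and let Proposition~\ref{anti} define numbers $\Delta_{n+1}$ and continuous maps
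$$\Xi_n:\FF(\theta_{n+1},\Delta_{n+1})\to\FF(\theta_n,\Delta_n)\qquad(n\ge m).$$
By Lemma~\ref{h}(a) and induction, $\Delta_n+3C_3\le x_n$. The spaces $\FF(\theta_n,\Delta_n)$ are compact and nonempty, so their inverse limit is nonempty. In other words, there is a sequence $F_n$ with $F_n=\Xi_n(F_{n+1})$ for all $n\ge m$.

The map $F_m$ has no cycle in $B_1$, since otherwise Proposition~\ref{anti}(a) would produce an infinite decreasing sequence of periods. Suppose $F_m$ were linearizable. It would have a linearizing map $B_r\to B_1$ for some $r>0$. By Proposition~\ref{anti}(b), each $F_n$ would have a linearizing map defined on the band of height $r\beta_m/\beta_n$. Then \eqref{width} gives
$$r\beta_m\le\beta_n\Delta_n\le\beta_nx_n\longrightarrow0,$$
a contradiction. Thus $F_m$ is not linearizable and has no small cycles. By Lemma~\ref{equiv}, there is a map with the same two properties and rotation number $\theta$.
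\end{proof}

Together with Proposition~\ref{incl}, this gives:

\begin{cor}\label{brjuno}
We have $\cB\subsetneq\cH'\subsetneq\cB'$. In particular, a circle map with Brjuno rotation number is linearizable if and only if it has no small cycles.
\end{cor}

\sect{9}{Siegel disks and biaccessibility} We pass from circle maps to Siegel disks by P\'erez-Marco's exterior construction \cite{PM2}, in the same way as \cite[Proposition 3]{Zakeri}.

\begin{thm}\label{siegel}
Let $f$ be holomorphic and injective in a Jordan domain $U\subset\C$. Suppose $f$ has a Siegel disk $S$ with rotation number $\theta$, and $\overline S\subset U$. If $\theta\in\cA$, in particular if $\theta$ is a Brjuno number, then every neighborhood of $\partial S$ contains infinitely many periodic orbits of $f$.
\end{thm}

\begin{proof}
Let $X\subset U$ be the union of $\overline S$ and the bounded components of its complement. Then $f(X)=X$ and $\partial X\subset\partial S$. Let $X_n$ be closed invariant disks with analytic boundary which increase to $S$. Let $\psi$ and $\psi_n$ be the Riemann maps from $\{|z|>1\}$ onto the complements of $X$ and $X_n$, with positive derivative at infinity. By Carath\'eodory's kernel theorem, $\psi_n\to\psi$ locally uniformly.

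Choose $\rho>1$ with $\psi(\{1<|z|\le\rho\})\subset U$. For large $n$, the map $g_n=\psi_n^{-1}\circ f\circ\psi_n$ is defined for $1<|z|\le\rho$. It extends by reflection to an injective holomorphic map on $1/\rho\le|z|\le\rho$, and it has rotation number $\theta$ on the unit circle. The maps $g_n$ converge uniformly on the two boundary circles, hence on the whole annulus. So $g=\psi^{-1}\circ f\circ\psi$ extends to an analytic diffeomorphism of the unit circle with rotation number $\theta$.

If $g$ were linearizable, $f$ would have an invariant Jordan curve in $U$ surrounding $X$. It would map the interior of this curve conformally onto itself, contradicting the maximality of $S$. By Theorem~\ref{main}, $g$ therefore has cycles in every neighborhood of the unit circle. They do not lie on the circle, and by symmetry we may take them outside it. Their images under $\psi$ are periodic orbits of $f$ in $U\setminus X$ which lie in arbitrarily small neighborhoods of $\partial X$. Each of them is at positive distance from $X$, so every such neighborhood contains infinitely many.
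\end{proof}

A polynomial has only finitely many nonrepelling cycles \cite{Milnor}, so in that case all but finitely many of these orbits are repelling. The first two parts of the next corollary are Zakeri's conjecture. The passage from (a) to (b) follows Kiwi \cite{Kiwi}.

\begin{cor}\label{zakeri}
Let $f(z)=z^2+c$ have a fixed Siegel disk $S$, and suppose $0\notin\partial S$. Then:
\begin{enumerate}
\item[(a)] Repelling cycles accumulate on $\partial S$: each neighborhood of $\partial S$ contains infinitely many of them.
\item[(b)] No external ray lands at the critical point $0$.
\item[(c)] The Julia set of $f$ has no biaccessible points.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{quad}(a), the rotation number is a Brjuno number. By Theorem~\ref{quad}(b), and since $\overline S$ contains no critical point, $f$ is injective on a Jordan domain containing $\overline S$. So (a) follows from Theorem~\ref{siegel}.

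Suppose the ray of angle $t$ lands at $0$. By the symmetry $z\mapsto-z$, so does the ray of angle $t+1/2$. These two rays and the point $0$ divide the plane into two domains, one of which contains $\overline S$. By (a), this domain contains infinitely many repelling cycles. Each of them is the landing set of a cycle of periodic rays \cite[\S18]{Milnor}, and these rays lie in the same domain. Hence angle doubling has infinitely many periodic orbits in one of the two semicircles bounded by $t$ and $t+1/2$. But a closed semicircle contains only one minimal invariant set of the doubling map \cite{BS}. This contradiction proves (b).

By Theorem~\ref{quad}(c), a ray landing at a biaccessible point would be mapped by some iterate to a ray landing at $0$. So (c) follows from (b).
\end{proof}

Dudko, Luo and Zhang have recently shown, using work of Buff, Ch\'eritat and Roesch, that the rotation number of a Siegel disk of any polynomial of degree at least $2$ is a Brjuno number \cite[Theorem I]{DLZ}. With their theorem, which is not used elsewhere in this paper, no arithmetical hypothesis is needed in any degree:

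\begin{cor}
Let $S$ be a Siegel disk of period $p$ of a polynomial $f$ of degree at least $2$. If $f^p$ is injective on a Jordan domain containing $\overline S$, then every neighborhood of $\partial S$ contains infinitely many repelling periodic orbits of $f^p$.
\end{cor}

\end{document}
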